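\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\epsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\medskip\noindent #1) \textbf{#2}\par\nobreak\smallskip}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{fact}{Fact}
\newtheorem*{isop}{Isoperimetry}
\newtheorem*{comp}{Compactness}
\newtheorem*{cyl}{Cylinders}
\newtheorem*{punct}{Puncturing}
\newtheorem*{inje}{Injectivity}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
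\newtheorem*{remark}{Remark}
\title{Ahlfors currents are averages of entire curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Kobayashi hyperbolicity, entire curves, currents}
\subjclass{32Q45, 32U40}

\begin{document}

\begin{abstract}
We prove that every Ahlfors current on a compact complex manifold is an
average of currents of equidistributed entire curves. Its restriction to
a subvariety and its diffuse part are therefore multiples of Ahlfors
currents. For limits of curves of arbitrary genus, we obtain the optimal
bound on the genera of the charged curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact complex manifold, with a Hermitian metric of area
form $\omega$. The distribution of an entire curve, that is, a nonconstant
holomorphic map $g:\C\to X$, is recorded by its Nevanlinna means
\[
N_r(g)=\frac1{\tau(r)}\int_0^r g_*[D_t]\,\frac{dt}{t}.
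\]
Here $D_t=\{|z|<t\}$, and $\tau(r)$ brings the mass to $1$. Along suitable
radii these means converge to closed positive currents, on which
McQuillan's work on the Green--Griffiths conjecture rests (\cite{McQ}, see
also \cite{Bru}). Such currents belong to a larger class, defined in
\cite{Du1} without reference to an entire curve.

By a \emph{curve with boundary} $S$ we mean a compact Riemann surface,
possibly disconnected, with smooth and possibly empty boundary, together
with a map to $X$ which is holomorphic, smooth up to the boundary and
nonconstant on each component. Areas, lengths and the current $[S]$ count
multiplicities.

\begin{definition}
An \emph{Ahlfors current} is a limit $T=\lim [S_n]/\area(S_n)$, where each
$S_n$ is a finite union of discs and
$\length(\partial S_n)=o(\area(S_n))$.
\end{definition}

Siu's decomposition writes $T$ as the sum of a singular part
$\sum\nu_j[C_j]$ and a diffuse part, which charges no curve. Duval proved
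in \cite{Du1}, for projective $X$, that the $C_j$ are rational or
elliptic. He then showed in \cite{Du2}, for any $X$, that if $T$ charges a
compact set $K$, its support contains an entire curve meeting $K$ in
positive area. This locates an entire curve, but it does not relate the
currents of that curve to $T$. In particular it leaves open whether the
diffuse part of $T$, or the part carried by a subvariety, still comes from
discs. Ahlfors currents form a compact convex set, whose extreme points
are discussed by Cattalani \cite{Cat}. It is also known that one entire
curve can generate many currents \cite{HX}, and even all of them when $X$
has a Runge property \cite{CFX}.

Our purpose is to recover the whole of $T$ from entire curves, on any $X$.
The curves we find are of a very regular kind.

\begin{definition}
An entire curve $g$ is \emph{equidistributed} if $N_r(g)$ has a limit
$T_g$ as $r\to\infty$, the support of $T_g$ is $\overline{g(\C)}$, and
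every analytic subset charged by $T_g$ contains $g(\C)$.
\end{definition}

An \emph{average} will be the integral of a measurable family of currents
over a probability space.

\begin{theorem}
The Ahlfors currents of $X$ are exactly the averages of currents $T_g$ of
equidistributed entire curves. An extremal Ahlfors current is itself of
the form $T_g$. It is moreover the limit of
$g_*[D_{r_n}]/\area(g(D_{r_n}))$ for radii $r_n\to\infty$ such that
$\length(g(\partial D_{r_n}))=o(\area(g(D_{r_n})))$.
\end{theorem}

Averages cannot be avoided. In $P^1(\C)\times C$, with $C$ of genus $2$,
each entire curve lies in one rational fibre, while the mean of two such
fibres gives an Ahlfors current. The theorem describes the singularities
as follows.

\begin{corollary}
Let $T$ be an Ahlfors current and $Y$ a countable union of analytic
subsets of $X$. Then $1_YT$ and $1_{X\setminus Y}T$ are nonnegative
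multiples of Ahlfors currents. If $1_YT\neq0$, its discs can be taken in
$Y$.

Hence a closed positive current of bidimension $(1,1)$ and mass $1$ is an
Ahlfors current if and only if the curves it charges are rational or
elliptic and its diffuse part is a multiple of an Ahlfors current.
\end{corollary}

The method applies to curves of any topology. Let $\chi_*(S)$ be the sum
of $\max(2\,\mathrm{genus}-2,0)$ over the components of $S$. The number of
boundary circles does not enter. For an irreducible curve $C\subset X$,
$\chi_*(C)$ refers to its normalization.

\begin{theorem}
Let $T=\lim[S_n]/\area(S_n)$, where the $S_n$ are curves with boundary and
$\length(\partial S_n)=o(\area(S_n))$. Put
$\kappa=\liminf\chi_*(S_n)/\area(S_n)$. Then the singular part
$\sum\nu_j[C_j]$ of $T$ satisfies
\[
\sum_j\nu_j\,\chi_*(C_j)\le\kappa .
\]
If $\kappa=0$, then $T$ is an Ahlfors current.
\end{theorem}

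For discs this inequality is the theorem of \cite{Du1}. It is optimal:
unions of copies of finitely many given $C_j$ achieve equality, with any
weights. For curves without boundary, the last assertion is due to
Cattalani \cite{Cat}. Together, the two theorems turn positivity along
entire curves into a uniform inequality.

\begin{corollary}
A real $(1,1)$-form $\varphi$ satisfies $\langle T_g,\varphi\rangle>0$ for
all equidistributed $g$ if and only if there are $\eta,M>0$ such that, for
every curve with boundary $S$,
\[
\eta\,\area(S)\le\int_S\varphi+M\big(\length(\partial S)+\chi_*(S)\big).
\]
\end{corollary}

When $X$ is hyperbolic we may take $\varphi=0$. This case contains the
inequalities of Demailly for closed curves \cite{Dem}, of Duval for discs
\cite{Du2}, of Saleur in terms of the Euler characteristic \cite{Sal}, and
of Liu, Yang and You for holomorphic curves of genus zero in $X$
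\cite{LYY}.

Here is the plan of the proof. We cap the boundary of $S_n$ at negligible
cost, and remove $O(\area(S_n))$ points so that no embedded disc has much
area in its central part. Seen from a random point through the universal
covering, the punctured curves converge to a measure on holomorphic discs.
This measure is invariant under the automorphisms of the disc and
represents $T$. Removing fewer points extends the discs, and the
Gauss--Bonnet formula then bounds the Poincar\'e area of their analytic
continuations by $2\pi\kappa$. If $\kappa=0$ these continuations are entire
curves. A maximal lemma for Brownian motion shows that they are
equidistributed.

Several of these ideas come from elsewhere. Puncturing a curve in order to
use its Poincar\'e metric goes back to Gromov \cite{Gro}. Covering lemmas
at the source are used in \cite{Du2}, and averages over the universal
covering in \cite{Cat}. The random base point is that of Benjamini and
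Schramm \cite{BS}, whose recurrence theorem for planar graphs is a
discrete analogue of the case $\kappa=0$. Limits of curves with genus
$O(\area)$ were shown to be laminar, in dimension two, by de Th\'elin
\cite{dT}. Controlling the loss of energy by an isoperimetric inequality
with a defect term is an idea of \cite{LYY}. Brownian motion along leaves
is due to Garnett \cite{Gar}, and Nevanlinna means of hyperbolic leaves
are studied in \cite{DNS}.

\section{Preliminaries}

We write $D=D_1$ and $\rho=2|dz|/(1-|z|^2)$. All Poincar\'e metrics have
curvature $-1$, and $|D_r|$ is the $\rho$-area of $D_r$. The letter $c$
stands for constants depending only on $X$ and on the choices made for it
in the next paragraph.

\step{a}{Almost holomorphic maps.}

Embed $X$ smoothly in $\R^N$, and let $d=\dim X$. There are $\delta>0$ and
finitely many pairs of smooth compactly supported maps
$\theta:\R^N\to\C^d$, $\theta':\C^d\to\R^N$ with the following property.
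For each $p\in X$, one of the pairs is a \emph{chart at $p$}: on
$X\cap B(p,5\delta)$, the map $\theta$ is holomorphic and
$\theta'\theta=\mathrm{id}$.

Let $u$ be a smooth map from a Riemann surface to $\R^N$. Its
\emph{energy} is the measure $e_u=|\nabla u|^2dx\,dy$. A point is
\emph{good} if $u$ is a holomorphic map into $X$ near it. The
\emph{defect} $b_u$ is the restriction of $e_u$ to the points that are not
good. Both measures are conformally invariant. In this paragraph, lengths
are those of images under $u$. By the coarea formula, the lengths $L(t)$
of the level curves $|u-p|=t$ satisfy
\begin{equation}\label{coarea}
\int_{t_1}^{t_2}L(t)\,dt\le e_u(\{t_1<|u-p|<t_2\}).
\end{equation}

\begin{isop}
There is $\eps_0>0$ such that, if $u$ is defined on a compact surface $U$
with smooth boundary of length $L$ and if $e_u(U)\le\eps_0$, then
$e_u(U)\le c\,(L^2+b_u(U))$.
\end{isop}

\begin{proof}
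Put $E=e_u(U)$. Cover $X$ by a fixed finite family of balls
$B(p_i,\delta)$ with $p_i\in X$. By \eqref{coarea} and Sard's theorem,
there is $t_i\in(\delta,2\delta)$ such that $U_i=\{|u-p_i|\le t_i\}$ has
piecewise smooth boundary of length at most $L+cE$. Let $\theta$ be a
chart at $p_i$ and $\omega_0$ the standard form of $\C^d$. On $U_i$ we
have $e_u\le c\,(\theta u)^*\omega_0+c\,b_u$. A primitive of $\omega_0$
has integral at most $c\ell^2$ on a loop of length $\ell$, so Stokes'
theorem gives $e_u(U_i)\le c(L+E)^2+c\,b_u(U)$. The $U_i$ cover the good
points. Hence $E\le c(L^2+E^2+b_u(U))$, and the term $cE^2$ is absorbed
when $\eps_0$ is small.
\end{proof}

\begin{comp}
There is $\eps_1>0$ with the following property. Let $\Omega\subset\C$ be
a domain, and let $u_n$ be uniformly bounded smooth maps, defined near any
given compact subset of $\Omega$ for large $n$. Suppose that on compact
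subsets their energies are bounded and their defects tend to $0$. Then a
subsequence converges in $L^2_{loc}$ to a map $u$ which is constant, or
holomorphic with values in $X$. If every point has a neighbourhood of
energy less than $\eps_1$ for large $n$, the convergence holds in
$W^{1,2}_{loc}$.
\end{comp}

\begin{proof}
Extract so that $u_n\to u$ weakly in $W^{1,2}_{loc}$, in $L^2_{loc}$ and
almost everywhere, and so that the energy measures converge. Outside a
discrete set, each point is the centre of a disc $\Delta$ whose double has
energy less than $\eps_1$ for large $n$. We first show that $u_n\to u$ in
$W^{1,2}_{loc}(\Delta)$. We may extract further for this purpose.

By the length--area principle, some concentric disc $\Delta_n$ between
$\Delta$ and its double has boundary of length at most $c\sqrt{\eps_1}$.
For small $\eps_1$ we may assume that all these loops lie in one ball
$B(p,\delta)$. Let $E(t)$ be the energy of $u_n$ on
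$\Delta_n\cap\{|u_n-p|>t\}$, and let $b=b_{u_n}(\Delta_n)$. Isoperimetry
and \eqref{coarea} give $E(t)\le cE'(t)^2+cb$ for almost every $t>\delta$.
As long as $E-cb$ is positive, its square root therefore decreases at a
rate at least $1/(2\sqrt c)$. For small $\eps_1$ this forces
$E(2\delta)\le cb$, which tends to $0$.

Let $V_n$ be the set of good points of $\Delta$ where
$|u_n-p|\le2\delta$. We have shown that
$e_{u_n}(\Delta\setminus V_n)\to0$. If $X$ misses
$\overline B(p,2\delta)$, then $V_n$ is empty and strong convergence
follows. Otherwise take a chart at a point of the intersection. Both
$\bar\partial(\theta u_n)$ and $\nabla(u_n-\theta'\theta u_n)$ vanish on
$V_n$, and they are bounded by $c|\nabla u_n|$ elsewhere. So they tend to
$0$ in $L^2(\Delta)$. By the interior estimate for $\bar\partial$,
$\theta u$ is holomorphic and $\theta u_n\to\theta u$ in
$W^{1,2}_{loc}(\Delta)$. Then $\theta'\theta u_n$ converges strongly, and
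so does $u_n$.

The energy of $\dist(u_n,X)$ is at most the defect, so $\dist(u,X)$ is
constant. If this constant is positive, almost every point eventually
fails to be good, and $\nabla u=0$ by Fatou's lemma. If it is zero, $u$
takes its values in $X$. The function $(|u_n-p|-2\delta)^+$ vanishes on
$\partial\Delta_n$ and its energy on $\Delta_n$ tends to $0$, so $u$ maps
$\Delta$ into $\overline B(p,2\delta)$. Since $\theta u$ is holomorphic,
so is $u$. Finally, a holomorphic map of finite area from a punctured disc
to $X$ extends over the puncture (see \cite{Sik}). This disposes of the
discrete set.
\end{proof}

\begin{cyl}
There is $\eps_2>0$ with the following property. Let $u$ be defined on a
compact flat cylinder $Z=I\times\R/\Z$, and suppose that each subcylinder
of height $1$ has energy at most $\eps_2$. For $H\ge1$, the part of $Z$ at
distance at least $H$ from the boundary has energy at most
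$c\,(1/H+b_u(Z))$.
\end{cyl}

\begin{proof}
We may assume that this part is nonempty. A subcylinder of height $H'$ and
energy $E$ contains a horizontal circle of length at most $\sqrt{E/H'}$.
So we can cut $Z$ along circles of length at most $\sqrt{\eps_2}$ into
pieces of height at most $2$. Take $\eps_2$ much smaller than $\eps_0$.
Set aside the two extreme pieces. Group the others into consecutive blocks
of energy between $\eps_0/2$ and $\eps_0$, leaving a remainder of energy
less than $\eps_0/2$. On each block, isoperimetry gives
$e_u\le c(4\eps_2+b_u)$, hence $e_u\le2c\,b_u$. Thus
$e_u(Z)\le\frac34\eps_0+2c\,b_u(Z)$.

If $e_u(Z)>\eps_0$, we get $e_u(Z)\le8c\,b_u(Z)$. Otherwise we apply
isoperimetry between two circles of length at most $\sqrt{\eps_0/H}$,
chosen within distance $H$ of the two ends.
\end{proof}

\step{b}{Punctured surfaces.}

The following lemma says where to puncture. In this paragraph, surfaces
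carry their Poincar\'e metric and may be disconnected.

\begin{punct}
Let $\mu$ be a finite measure without atoms on a hyperbolic Riemann
surface $\Sigma$, and let $M>0$. There is a set $P$ of at most
$\mu(\Sigma)/M$ points such that $\mu(\psi(D_{1/20}))\le M$ for every
injective holomorphic map $\psi:D\to\Sigma\setminus P$.
\end{punct}

\begin{proof}
Call an open ball \emph{heavy} if its mass exceeds $M$. Since $\mu$ is
finite and has no atom, the radii of heavy balls are bounded below. Choose
disjoint heavy balls one after another, each with radius at most twice the
infimum of the radii still available. The process stops after at most
$\mu(\Sigma)/M$ steps. Let $P$ be the set of centres. A heavy ball
$B(x,r)$ meets a chosen ball, and the first one that it meets has radius
at most $2r$. So $B(x,3r)$ meets $P$.

Given $\psi$, lift it to the universal covering as an injective map
$\tilde\psi:D\to D$ fixing $0$, and put $s=|\tilde\psi'(0)|\le1$. Koebe's
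theorems give $\tilde\psi(D)\supset D_{s/4}$ and
$\tilde\psi(D_{1/20})\subset D_{s/18}$. The hyperbolic radius $r$ of
$D_{s/18}$ is less than a third of that of $D_{s/4}$. Hence
$B(\psi(0),3r)\subset\psi(D)$ misses $P$. The ball $B(\psi(0),r)$, which
contains $\psi(D_{1/20})$, is therefore not heavy.
\end{proof}

To apply this to covering maps, we need to know where they are injective.

\begin{inje}
Let $q_n$ be universal covering maps defined on $D_{R_n}$, with
$R_n\to R\in[1,\infty]$, all injective on a fixed disc $D_r$. For each
compact subset of $D_R$ there is $r'>0$ such that, for large $n$, $q_n$ is
injective on the discs of radius $r'$ centred on that subset.
\end{inje}

\begin{proof}
Otherwise, along a subsequence, there are deck transformations
$\gamma_n\ne\mathrm{id}$ and points $z_n$ such that $z_n$ and
$\gamma_n(z_n)$ tend to the same point $z\in D_R$. As $\gamma_n$ is an
isometry of $D_{R_n}$, we have $|\gamma_n'(z_n)|\to1$. By Koebe's
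distortion theorem we may assume that $\gamma_n$ converges locally
uniformly on $D_R$. The limit fixes $z$, while $\gamma_n-\mathrm{id}$ has
no zero. By Hurwitz's theorem the limit is the identity. So
$\gamma_n(0)\to0$, which contradicts injectivity on $D_r$.
\end{proof}

In particular, the injectivity radii at two points at bounded distance
tend to $0$ together. We shall also use the collar theorem (see
\cite{Bus}), in the following form. A hyperbolic surface $\Sigma$ of
finite area contains at most $\area(\Sigma)$ disjoint conformal cylinders
$I\times\R/\Z$, around its short geodesics and its cusps, with this
property: for every $H$, the points of injectivity radius less than a
universal constant $\eta(H)>0$ lie in these cylinders, at flat distance at
least $H$ from their boundary.

\step{c}{Leaves and invariant measures.}

Let $\cL$ be the set of all germs of irreducible analytic curves in $X$.
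The normalization of a germ, which sends each of its points to the germ of
the branch there, is a chart for $\cL$. Two distinct germs at a point meet
only at that point, so $\cL$ is Hausdorff. Its connected components are
thus Riemann surfaces, mapped holomorphically to $X$. We call them
\emph{leaves}. Every nonconstant holomorphic map $h:D\to X$ lifts to a map
$\tilde h$ into a leaf $\cL_h$. If $h(D)$ lies in an irreducible compact
curve, $\cL_h$ is the normalization of that curve.

Let $\cH$ be the compact space of holomorphic maps $h:D\to X$ with
$|dh|\le2\rho$, and let $\cH^*$ be the subset of nonconstant maps. The
group $G=\mathrm{Aut}(D)$ acts on them by composition. If $h'(0)\ne0$, let
$k(h)$ be the ratio at $0$ of the pull-back by $\tilde h$ of the
Poincar\'e metric of $\cL_h$ to $\rho$. It is understood that $k(h)=0$
when $\cL_h$ is not hyperbolic. By the Schwarz lemma,
\begin{equation}\label{kob}
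k(h)=\inf 1/R,
\end{equation}
where the infimum is over the factorizations $h=g\circ\phi$ near $0$ with
$g:D_R\to X$ holomorphic, $\phi(0)=0$ and $|\phi'(0)|=1$. Shrinking the
domains and bounding $g'$ and $\phi$, we see that $\{k<t\}$ is a countable
union of compact sets. So $k$ is a Borel function.

A rotation invariant function $w$ on $\cH$ gives, for each $h$, a function
$w_h$ on $D$. It is defined by $w_h(z)=w(h\circ\gamma)$, for any
$\gamma\in G$ with $\gamma(0)=z$. A $(1,1)$-form $\varphi$ on $X$ gives a
bounded continuous function $\hat\varphi$ on $\cH$, defined by
$h^*\varphi=\hat\varphi_h\,\rho^2$. To a finite $G$-invariant measure
$\Lambda$ on $\cH^*$ we attach the positive current
\[
\langle T_\Lambda,\varphi\rangle=\int\hat\varphi\,d\Lambda .
\]
Invariance and Fubini's theorem give, for $w$ nonnegative or bounded,
\begin{equation}\label{fub}
\int\Big(\int_{D_r}w_h\,\rho^2\Big)d\Lambda(h)=|D_r|\int w\,d\Lambda .
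\end{equation}
Thus $h'(0)\neq0$ almost everywhere. The trace measure
$T_\Lambda\wedge\omega$ is the image of $\hat\omega\Lambda$ under
$h\mapsto h(0)$. By \eqref{fub}, $T_\Lambda$ charges a Borel set $K$ if
and only if the discs meeting $K$ in positive area form a set of positive
measure.

\section{Proof of the theorems}

Take $S_n$, $T$ and $\kappa$ as in Theorem 2, and put $a_n=\area(S_n)$. We
may assume that $\kappa$ is finite and, after extraction, that it is a
limit. The first three steps establish the following statement. The fourth
is ergodic, and the fifth concludes.

\begin{proposition}
There is a finite $G$-invariant measure $\Lambda$ on $\cH^*$ such that
$T=T_\Lambda$ and $\int k^2\,d\Lambda\le2\pi\kappa$.
\end{proposition}

Test forms $\varphi$ will be smooth, and extended to compactly supported
$2$-forms on $\R^N$.

\step{a}{Capping and puncturing.}

Consider a boundary circle of $S_n$, of length $\ell$. Parametrize it
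smoothly by the unit circle so that its image is traversed at speed at
most $c\ell$, and weld a disc along this parametrization. Extend the map
harmonically to this disc, with values in $\R^N$. If $x_m$ are the Fourier
coefficients of its boundary values, the extension has energy at most
\[
c\sum|m||x_m|^2\le
c\Big(\sum|x_m|^2\Big)^{1/2}\Big(\sum m^2|x_m|^2\Big)^{1/2}\le c\ell .
\]
Do this for every boundary circle, and smooth the result inside the added
discs. We obtain a closed Riemann surface $\hat S_n$ with the same genera
as $S_n$, and a smooth map $F_n$ from $\hat S_n$ to a fixed closed ball of
$\R^N$. It extends the given map, and its energy outside $S_n$ is
$o(a_n)$. Its energy $e_n$ and its defect $b_n$ therefore satisfy
\begin{equation}\label{cap}
e_n(\hat S_n)\le ca_n,\qquad b_n(\hat S_n)=o(a_n),\qquad
\frac1{a_n}\int F_n^*\varphi\to\langle T,\varphi\rangle .
\end{equation}

Now replace all the components by connected coverings of one large degree:
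unramified ones in positive genus, and power maps in genus zero. Multiply
$a_n$ by this degree. This preserves \eqref{cap} and the ratio
$\chi_*/a_n$, and lets us assume that $\hat S_n$ has $o(a_n)$ components.
Removing three points from each of them gives a hyperbolic surface
$\Sigma_n$.

Choose $\lambda_n\to\infty$ with $\lambda_nb_n(\hat S_n)\le a_n$, and put
$\mu_n=e_n+\lambda_nb_n$. Fix $\eps>0$, small in terms of $X$ only. For
each integer $j\ge0$, apply the puncturing lemma to $\mu_n$ with
$M=2^j\eps$. It gives a set $P_{n,j}$ of at most $c2^{-j}a_n$ points. Put
\[
\Sigma_{n,j}=\Sigma_n\setminus P_{n,j},\qquad
\Sigma_n'=\Sigma_n\setminus\bigcup_jP_{n,j}.
\]
By the Gauss--Bonnet formula, their Poincar\'e areas satisfy
\begin{equation}\label{gb}
\area(\Sigma_{n,j})\le2\pi(\kappa+c2^{-j}+o(1))\,a_n,\qquad
\area(\Sigma'_n)=O(a_n).
\end{equation}
By construction, for every injective holomorphic map
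$\psi:D\to\Sigma_{n,j}$,
\begin{equation}\label{net}
e_n(\psi(D_{1/20}))\le2^j\eps,\qquad
b_n(\psi(D_{1/20}))\le2^j\eps/\lambda_n .
\end{equation}
In particular this holds with $j=0$ for discs in $\Sigma_n'$.

Let $\Sigma_n'(\eta)$ be the part of $\Sigma'_n$ where the injectivity
radius is less than $\eta$. It carries little energy:
\begin{equation}\label{thin}
\lim_{\eta\to0}\,\limsup_n\frac{e_n(\Sigma_n'(\eta))}{a_n}=0 .
\end{equation}
Indeed, shorten each collar of $\Sigma_n'$ by $1$ at its finite ends. A
subcylinder of height $1$ is then covered by boundedly many discs of
radius $1/40$, whose concentric discs of radius $1/2$ are embedded. By
\eqref{net} its energy is at most $c\eps$, and we take $c\eps\le\eps_2$.
Apply the lemma on cylinders to each collar, exhausting it if it is a
cusp, and add. This bounds $e_n(\Sigma_n'(\eta(H+1)))$ by
$c\,\area(\Sigma'_n)/H+c\,b_n(\hat S_n)$, and \eqref{thin} follows.

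\step{b}{The invariant measure.}

Let $U_n$ be the unit tangent bundle of $\Sigma'_n$. A vector $v\in U_n$
determines a universal covering $p_v$ of its component by $D$, with
$p_v'(0)$ a positive multiple of $v$. Put $u_v=F_n\circ p_v$. Let
$\iota(v)$ be the minimum of $1$ and the injectivity radius at $p_v(0)$.
The group $G$ acts on $U_n$ by $p_{v\gamma}=p_v\circ\gamma$. It preserves
the Liouville measure $dv$, which we normalize so that it projects to the
Poincar\'e area. As in \eqref{fub}, every integrable $2$-form $\beta$ on
$\Sigma'_n$ satisfies
\begin{equation}\label{liou}
\int_{U_n}\Big(\int_{D_r}p_v^*\beta\Big)dv=|D_r|\int_{\Sigma_n'}\beta .
\end{equation}

\begin{fact}
Let $v_n\in U_n$ with $\iota(v_n)$ bounded below. A subsequence of
$u_{v_n}$ converges in $W^{1,2}_{loc}(D)$ to a constant or to an element
of $\cH^*$.
\end{fact}

\begin{proof}
By the injectivity lemma and \eqref{net}, every point of $D$ has a
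neighbourhood on which, for large $n$, the energy is at most $\eps$ and
the defect at most $\eps/\lambda_n$. Taking $\eps<\eps_1$, compactness
gives a strong limit $h$, constant or holomorphic into $X$. It remains to
see that $|dh|\le2\rho$. The family of possible limits is $G$-invariant,
so it suffices to show that $|h'(0)|<4$.

The holomorphic maps $f:D\to X$ with $|f'(0)|=1$ and $|f'|\le2$ form a
compact family. So there are $r_0,\eps_3>0$ such that each of them is
injective on $\overline D_{r_0}$ and has energy more than $\eps_3$ on
$D_{r_0/20}$. Take $\eps\le\eps_3$, and suppose that $|h'(0)|\ge4$. As in
Brody's lemma, let $z_0$ maximize $(\frac12-|z|)|h'(z)|$, and put
$A(z)=z_0+z/|h'(z_0)|$. Then $A(D)\subset D_{1/2}$, and $h\circ A$ belongs
to the family.

For large $n$, the map $p_{v_n}\circ A$ is injective on $D_{r_0}$.
Otherwise deck transformations identifying two points of $A(D_{r_0})$
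would accumulate at some $\gamma\in G$ with $h\circ\gamma=h$. This
$\gamma$ would identify two points of $A(\overline D_{r_0})$, distinct by
the injectivity lemma, which is impossible. So by \eqref{net}, $h\circ A$
has energy at most $\eps$ on $D_{r_0/20}$, a contradiction.
\end{proof}

Let $\cM$ be the space of measurable maps from $D$ to our fixed ball of
$\R^N$, with the $L^2$ topology of Lebesgue measure. It is a Polish space
on which $G$ acts continuously, and it induces the usual topology on
$\cH$. Let $\Lambda_n$ be the image of $dv/a_n$ under $v\mapsto u_v$.
These measures are invariant, and their masses are bounded by \eqref{gb}.
By \eqref{liou} and \eqref{cap}, the integral of $e_u(D_r)$ against
$\Lambda_n$ is bounded for each $r<1$. Markov's inequality and Rellich's
theorem show that the $\Lambda_n$ are tight. We extract a weak limit
$\Lambda$, which is finite and invariant.

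We shall record along with $u_v$ the number $\iota(v)$, and at times one
more bounded real quantity. The joint image measures are still tight.
After extraction they converge to a measure $\tilde\Lambda$ with first
marginal $\Lambda$. Every point in the support of $\tilde\Lambda$ is the
limit, along a subsequence, of the data of vectors $v_n\in U_n$.

If $\iota(v)$ is small, the injectivity radius is small on all of
$p_v(D_r)$. So \eqref{liou}, applied to the restriction of $e_n$ to a thin
part, and \eqref{thin} give
\begin{equation}\label{thin2}
\lim_{\eta\to0}\,\limsup_n\frac1{a_n}\int_{\iota<\eta}e_{u_v}(D_r)\,dv=0,
\qquad
\lim_{\eta\to0}\int_{\iota<\eta}e_u(D_r)\,d\tilde\Lambda=0 .
\end{equation}
The second limit follows from the first by lower semicontinuity of the
energy. Hence almost every $u$ with $\iota=0$ is constant. By the Fact,
almost every nonconstant $u$ lies in $\cH^*$.

Let us check that no mass is lost. Put $\Phi(u)=\int_{D_{1/2}}u^*\varphi$.
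By \eqref{liou} and \eqref{cap},
\[
\frac1{a_n}\int\Phi(u_v)\,dv\to|D_{1/2}|\,\langle T,\varphi\rangle .
\]
Let $\xi:[0,1]\to[0,1]$ be continuous, equal to $0$ near $0$ and to $1$ on
$[\eta,1]$. The quantity $y=\xi(\iota(v))\Phi(u_v)$ is uniformly bounded,
by the injectivity lemma and \eqref{net}, and we record it. The strong
convergence in the Fact shows that $y=\xi(\iota)\Phi(u)$ on the support of
$\tilde\Lambda$. So $\frac1{a_n}\int y\,dv$ tends to
$\int\xi(\iota)\Phi\,d\tilde\Lambda$. Since $|\Phi(u)|$ is bounded by a
multiple of $e_u(D_{1/2})$, \eqref{thin2} allows us to let $\eta\to0$. We
get
\[
|D_{1/2}|\,\langle T,\varphi\rangle=\int\Phi\,d\Lambda .
\]
Constant maps contribute nothing, and we discard them from $\Lambda$. By
\eqref{fub} the last equality then reads $T=T_\Lambda$.

\step{c}{Poincar\'e area of the leaves.}

Fix $j$. This time we record the ratio $t(v)\in(0,1]$ of the Poincar\'e
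metric of $\Sigma_{n,j}$ to that of $\Sigma'_n$ at $p_v(0)$. The integral
of $t(v)^2dv$ is the area of $\Sigma_{n,j}$. So by \eqref{gb},
\begin{equation}\label{t2}
\int t^2\,d\tilde\Lambda\le2\pi(\kappa+c2^{-j}).
\end{equation}

Let $(h,\iota,t)$ be a point of the support of $\tilde\Lambda$ with
$\iota>0$, $h\in\cH^*$ and $h'(0)\neq0$. We claim that $k(h)\le t$. Take
vectors $v_n$ whose data converge to this point, and put $R_n=1/t(v_n)$,
so that $R_n\to R=1/t\in[1,\infty]$. Let $q_n$ be a universal covering by
$D_{R_n}$ of the relevant component of $\Sigma_{n,j}$, with
$q_n(0)=p_{v_n}(0)$. We can write $p_{v_n}=q_n\circ\phi_n$ with
$\phi_n(0)=0$. The choice of $R_n$ means that $|\phi_n'(0)|=1$.

Since $\iota>0$, the maps $p_{v_n}$ are injective on a fixed disc $D_r$.
Hence so are the $\phi_n$, and by Koebe's theorem the $q_n$ are injective
on $D_{r/4}$. After extraction, $\phi_n$ converges on $D_r$ to an
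injective map $\phi$. By the injectivity lemma and \eqref{net}, the maps
$F_n\circ q_n$ have bounded energy on compact subsets of $D_R$, and their
defects tend to $0$ there. Compactness gives a limit $g$ on $D_R$, with
$h=g\circ\phi$ near $0$. This limit is not constant, so it is holomorphic
into $X$. By \eqref{kob}, $k(h)\le1/R=t$, as claimed.

Now \eqref{t2} gives $\int k^2d\Lambda\le2\pi(\kappa+c2^{-j})$. The
measure $\Lambda$ does not depend on $j$, so letting $j\to\infty$ proves
the Proposition.\hfill$\square$

\step{d}{Equidistribution.}

\begin{lemma}
Let $\Lambda$ be an ergodic invariant probability measure on $\cH^*$ with
$k=0$ almost everywhere, and let $T$ be the multiple of $T_\Lambda$ of
mass $1$. Then $T=T_g$ for an equidistributed entire curve $g$. Given a
Borel set $K$ charged by $T$, we can choose $g$ meeting $K$ in positive
area.
\end{lemma}

\begin{proof}
Let $B_s$ be the Brownian motion of $(D,\rho)$ started at $0$, with
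generator half the Laplacian. It is defined for all times. For rotation
invariant functions put $Qw(h)=\E\,w_h(B_1)$. This operator preserves
$\Lambda$-integrals.

We begin with a maximal inequality, obtained by Garsia's argument for
Hopf's lemma (see \cite{Kre}). Let $w$ be a bounded rotation invariant
Borel function with $\int w\,d\Lambda<0$. We claim that for almost every
$h$,
\begin{equation}\label{max}
\sup_\sigma\ \E\int_0^\sigma w_h(B_s)\,ds<\infty,
\end{equation}
where $\sigma$ runs over the bounded stopping times.

Put $\bar w(h)=\E\int_0^1w_h(B_s)\,ds$, which has the same integral as
$w$. Define $W_0=0$ and $W_{i+1}=(\bar w+QW_i)^+$. These bounded functions
increase to a function $W$ with values in $[0,\infty]$, and
$W\ge\bar w+QW$. Moreover
\[
\int_{W_{i+1}>0}\bar w\,d\Lambda\ \ge\
\int W_{i+1}\,d\Lambda-\int QW_i\,d\Lambda\ \ge\ 0 .
\]
So $\bar w$ has nonnegative integral on $\{W>0\}$, and $\{W=0\}$ must have
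positive measure. Where $W(h)=0$, $QW(h)$ is finite. Since the heat kernel
is positive, $W_h$ is then finite almost everywhere on $D$. This last
property is $G$-invariant, so by ergodicity it holds for almost every $h$.
By \eqref{fub}, $W<\infty$ almost everywhere.

When $W(h)<\infty$, the sequence $W_h(B_i)+\sum_{m<i}\bar w_h(B_m)$ is a
supermartingale. Stop it at the smallest integer $\sigma'\ge\sigma$. Using
the Markov property and $W\ge0$, we obtain
\[
\E\int_0^{\sigma'}w_h(B_s)\,ds=\E\sum_{m<\sigma'}\bar w_h(B_m)\le W(h).
\]
So the supremum in \eqref{max} is at most $W(h)+\sup|w|$. This proves the
claim.

Next, when $h$ has law $\Lambda$, the variables
$\int_i^{i+1}\hat\omega_h(B_s)\,ds$ form a stationary sequence and are
almost surely positive. By Poincar\'e recurrence, for almost every $h$,
\begin{equation}\label{div}
\int_0^\infty\hat\omega_h(B_s)\,ds=\infty\quad\text{almost surely.}
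\end{equation}

We now fix one disc $h$, with the following properties, each of which
holds almost everywhere. Its leaf is not hyperbolic, it satisfies
\eqref{div}, and $h(D)$ lies in the support of $T$ (see 1.c)). It also
satisfies \eqref{max} for all $w=\hat\varphi-a\hat\omega$, where $\varphi$
runs over a countable dense set of real forms stable under change of sign,
and $a>\langle T,\varphi\rangle$ is rational. If $T$ charges $K$, we may
require that $h$ meet $K$ in positive area, by 1.c) and ergodicity.

If $\cL_h$ is a plane, a cylinder or a torus, its universal covering gives
an entire curve $g$ and a holomorphic function $\phi$ on $D$ with
$h=g\circ\phi$ and $\phi(0)=0$. If $\cL_h$ is a sphere, we identify it
with $\C\cup\{\infty\}$ so that $\tilde h(0)=0$. The same formula then
holds off the poles of the meromorphic function $\phi=\tilde h$, which
$B_s$ almost surely avoids.

By L\'evy's theorem on conformal invariance (see \cite{RY}),
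$\phi(B_s)=\beta_{\vartheta(s)}$, where $\beta$ is a plane Brownian motion
started at $0$ and $\vartheta'(s)=(|d\phi|/\rho)^2(B_s)$. Writing
$g^*\varphi=\varphi_g\,dx\,dy$, we have
\[
\int_0^s\hat\varphi_h(B_{s'})\,ds'
=\int_0^{\vartheta(s)}\varphi_g(\beta_{s'})\,ds' .
\]
With $\varphi=\omega$, \eqref{div} shows that $\vartheta(s)\to\infty$. So
$\phi(B_s)$ runs through the entire path of $\beta$. In particular
$\phi(D)$ is dense in $\C$, and the first time $\sigma_r$ at which
$|\phi(B_s)|=r$ corresponds to the exit of $\beta$ from $D_r$. The Green
function of $D_r$ then gives
\[
\E\int_0^{\sigma_r}\hat\varphi_h(B_s)\,ds
=\frac1\pi\int_{D_r}\log\frac r{|z|}\ g^*\varphi
=\frac{\tau(r)}\pi\,\langle N_r(g),\varphi\rangle .
\]
This is finite for $\varphi=\omega$. By dominated convergence, the bound
\eqref{max} therefore extends to the times $\sigma_r$. So
$\tau(r)\big(\langle N_r(g),\varphi\rangle-a\big)$ is bounded above
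independently of $r$. As $\tau(r)\to\infty$, we get
$\limsup\langle N_r(g),\varphi\rangle\le a$. Varying $a$ and $\varphi$, we
conclude that $N_r(g)\to T$.

The support of $T$ is thus contained in $\overline{g(\C)}$. Conversely it
contains $h(D)$, which is dense in $\overline{g(\C)}$. Finally, suppose
that $T$ charges an analytic subset $Y$. By 1.c) and ergodicity, almost
every disc meets $Y$ in positive area, and so lies in $Y$. Hence $T$ is
supported in $Y$, and $g(\C)\subset Y$.
\end{proof}

\step{e}{End of the argument.}

For $Y\subset X$, let $\cA(Y)$ be the set of Ahlfors currents that come
from discs in $Y$, and put $\cA=\cA(X)$. The set $\cA(Y)$ is compact, by a
diagonal argument. It is convex, since we may take unions of repeated
copies of discs. So it is stable under averages.

Let $g$ be equidistributed. Write $a(t)$ for the area of $g(D_t)$ and
$l(t)$ for the length of its boundary. Let $\cA_g\subset\cA(g(\C))$ be the
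compact set of limits of $g_*[D_{t_n}]/a(t_n)$, where $t_n\to\infty$ and
$l(t_n)/a(t_n)\to0$. We recall why $T_g$ is an average of elements of
$\cA_g$ (compare \cite{Bru}).

The mean $N_r(g)$ is the average of the currents $g_*[D_t]/a(t)$ for the
probability measure $a(t)\,dt/(t\,\tau(r))$ on $(0,r)$. This measure
escapes to infinity with $r$. Since $l^2\le2\pi t\,a'$ and $a=t\tau'$, we
have
\[
\Big(\int_1^rl(t)\,\frac{dt}t\Big)^2\le2\pi\,r\tau'(r)\log r .
\]
The right side is $o(\tau(r)^2)$ along a sequence of radii, for otherwise
$\int^\infty\tau'/\tau^2$ would diverge. Along this sequence the mean
value of $l/a$ tends to $0$. Any limit of the corresponding measures on
currents is then carried by $\cA_g$, and its barycentre is $T_g$. In
particular $T_g\in\cA(g(\C))$, and every average of currents $T_g$ is an
Ahlfors current.

\begin{proof}[Proof of Theorem 1]
Let $T$ be an Ahlfors current or, more generally, a limit as in Theorem 2
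with $\kappa=0$. By the Proposition, $T=T_\Lambda$ with $k=0$ almost
everywhere. Decompose $\Lambda$ into ergodic components. Almost all of
them are carried by $\cH^*\cap\{k=0\}$, so the Lemma applies to them.
After normalizing the masses, this expresses $T$ as an average of currents
of equidistributed curves.

A probability measure on $\cA$ whose barycentre is an extreme point is a
Dirac mass. So an extremal $T$ equals one of the $T_g$. Applying the same
remark to the above measure on $\cA_g$, we get $T\in\cA_g$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
We have just seen that $T\in\cA$ when $\kappa=0$. In general, let $\cH_j$
be the set of $h\in\cH^*$ with $h(D)\subset C_j$. These sets are disjoint.
By \eqref{fub}, $\cH_j$ agrees with $\{h(0)\in C_j\}$ up to a null set. So
the image of $\hat\omega\Lambda|_{\cH_j}$ under $h\mapsto h(0)$ is
$\nu_j\,\omega|_{C_j}$. On $\cH_j$ the leaf is the normalization of $C_j$.
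Hence $k(h)^2/\hat\omega(h)$ is the density at $h(0)$ of its Poincar\'e
area with respect to $\omega$, taken as $0$ in genus at most $1$. By the
Gauss--Bonnet formula,
\[
\int_{\cH_j}k^2\,d\Lambda=2\pi\,\nu_j\,\chi_*(C_j).
\]
Summing over $j$, we conclude by the Proposition.
\end{proof}

\begin{proof}[Proof of Corollary 1]
Write $T$ as an average of currents $T_g$. If $T_g$ charges $Y$, it
charges one of the analytic subsets making up $Y$. That subset then
contains $g(\C)$ and carries $T_g$, and $T_g\in\cA(Y)$. So $1_YT$ is the
integral of the $T_g$ that charge $Y$, and $1_{X\setminus Y}T$ is the
integral of the others. This proves the first part.

Taking $Y=\bigcup C_j$ shows that the diffuse part of $T$ is a multiple of
an Ahlfors current, and the $C_j$ are rational or elliptic by Theorem 2.
Conversely, $[C]/\area(C)$ lies in $\cA$ when $C$ is rational or elliptic,
again by Theorem 2, and $\cA$ is stable under averages.
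\end{proof}

\begin{proof}[Proof of Corollary 2]
If no constants $\eta,M$ exist, there are curves $S_n$ with
\[
\int_{S_n}\varphi+n\big(\length(\partial S_n)+\chi_*(S_n)\big)
<\frac1n\area(S_n).
\]
A subsequence gives a limit $T$ as in Theorem 2, with $\kappa=0$ and
$\langle T,\varphi\rangle\le0$. As $T$ is an average of currents $T_g$,
one of them satisfies $\langle T_g,\varphi\rangle\le0$. For the converse,
apply the inequality to unions of discs defining $T_g$.
\end{proof}

\begin{remark}
The theorem of \cite{Du2} was not used, and it follows from the proof. If
an Ahlfors current $T$ charges a Borel set $K$, so does one of its ergodic
components supported in the support of $T$, and the Lemma provides the
curve. Note also that convergence along all radii is proved for the
Nevanlinna means only. For the discs $g(D_r)$ themselves we obtain a
sequence of radii, in the extremal case, and we do not know whether all
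radii can be used.
\end{remark}

\end{document}
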